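\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{defn}{Definition}
\newtheorem{obs}{Observation}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\vol}{vol}
\newcommand{\E}{\mathbb{E}}

\title{Competitive Online Search Trees on Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study self-adjusting search trees whose search space is the vertex set of an arbitrary connected graph. The model contains list update (complete graphs), binary search trees (paths), and the search trees on trees of Bose, Cardinal, Iacono, Koumoutsos, and Langerman. We give a deterministic online algorithm that is $\log^{O(1)} n$-competitive on every $n$-vertex graph. To our knowledge, no sublinear ratio was known. On graphs of bounded treewidth we achieve the ratio $O(\log\log n)$. We also show that dynamic optimality is false for graphs: on certain chordal graphs every online algorithm, even a randomized one, has ratio $\Omega(\log\log n)$. Both upper bounds start from the method of Bose et al., which measures the offline cost against a fixed reference tree and closes that tree so that its parts can be handled separately.
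\end{abstract}

\section{Introduction}

\subsection{Problem and Motivation}

Linked lists and binary search trees (BSTs) are the two classical self-adjusting data structures~\cite{ST85a,ST85b}. They are usually analyzed separately, but they are instances of a single model.

\paragraph{Searching Vertices of a Graph.}
A \emph{search tree on a graph} $G$ has some vertex $r$ at its root, and below $r$ a search tree on each component of $G-r$. Finding a vertex costs its depth, and the tree can be modified by \emph{rotations}. If $G$ is a path, this is a BST. If $G$ is complete, it is a list, and a rotation exchanges two consecutive items.

\paragraph{Adaptive Lists and Trees.}
An online algorithm sees the searches one at a time, and is compared with an offline algorithm that knows them all. On complete graphs, move-to-front is $O(1)$-competitive~\cite{ST85a}. On paths, Tango trees are $O(\log\log n)$-competitive~\cite{DHIP07}, and the \emph{dynamic optimality} conjecture asks for $O(1)$. Bose et al.~\cite{BCIKL20} extended the Tango bound from paths to all trees.

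\paragraph{Adaptive Search Trees on Graphs.}
Little is known beyond these cases. A static tree of minimum height has competitive ratio at most the tree-depth of $G$. This is $O(k\log n)$ for treewidth $k$, but it is linear in $n$ already for bounded-degree expanders. Two questions arise. Does every graph have a good online search tree? And can dynamic optimality hold for all graphs?

\subsection{Our Results}

We answer the first question positively and the second negatively.

\paragraph{Upper Bounds.}
Our main result is a deterministic $O(\log^{21} n)$-competitive algorithm for every connected graph (Theorem~\ref{thm:main}). We have not optimized the exponent. For treewidth $k$ we give a simpler algorithm with ratio $O(k^2\log(k\log n))$, which is $O(\log\log n)$ for fixed $k$ (Theorem~\ref{thm:tw}).

\paragraph{Lower Bounds.}
The main algorithm is compared with a new lower bound on the offline cost (Theorem~\ref{thm:phase}). We also construct graphs on which every randomized online algorithm has ratio $\Omega(\log\log n)$ (Theorem~\ref{thm:online}).

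\medskip
The exact ratio for general graphs, between $\log\log n$ and $\log^{21}n$, remains open, and the lower bound says nothing about paths. As is usual, we count only pointer moves and rotations. Outside this count, the main algorithm computes minimum balanced separators once, which we do not claim can be done in polynomial time.

\paragraph{Organization.}
Section~\ref{sec:model} defines the model and Section~\ref{sec:lb} bounds the offline cost from below. Section~\ref{sec:ub} contains the main algorithm. Section~\ref{sec:tw} treats bounded treewidth, and Section~\ref{sec:online} proves the online lower bound.

\subsection{Related Work}

\paragraph{Search trees on graphs.}
These trees are also called elimination trees. Their minimum height is the tree-depth~\cite{NO12}, and their rotation graph is the skeleton of the graph associahedron~\cite{CD06}. They are the subject of Berendsohn's thesis~\cite{B24}.

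\paragraph{Dynamic optimality.}
The closest work is that of Bose et al.~\cite{BCIKL20}. They generalize Wilber's interleave bound~\cite{W89,DHIP07} and introduce \emph{Steiner-closed} search trees. Berendsohn and Kozma~\cite{BK22} showed that these are the search trees in which every subtree has at most two neighbors in $G$, and used them to define statically optimal splay trees on trees. Recent preprints prove ratios $\widetilde O(\log\log n)$ for Splay~\cite{CHH26} and $O(\log\log n)$ for Greedy~\cite{L26}. All these competitive results require $G$ to be a tree.

\paragraph{Tools from elsewhere.}
The linkedness of minimum balanced separators (Lemma~\ref{lem:linked}) is used by Long, Pettie, and Saranurak~\cite{LPS25}. Our rank function is modeled on the matroid of a tangle~\cite{RS91}, and our closed cuts on the furthest minimum cuts of~\cite{M06}. We use multiplicative updates as in the online cut algorithms of Alon et al.~\cite{AAABN06}, and round by region growing~\cite{LR99,GVY96}. Postponing rotations goes back to Lucas~\cite{L88}. The request distribution in Section~\ref{sec:online} is essentially Meyerson's for the parking permit problem~\cite{M05}. We prove the versions of these tools that we need.

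\subsection{From Trees to General Graphs}

Three difficulties appear once $G$ has cycles.

\paragraph{Large Separators.}
A balanced separator may have $n/2$ vertices. A frequently requested vertex cannot stay below all of them, so it must be cut off from most of the separator by a few vertices placed higher up.

\paragraph{Many Cuts.}
A set of requests can be cut off in many ways. The best cut depends on future requests, and may be far from those seen so far.

\paragraph{Expensive Cuts.}
A small cut may run through another dense part of the graph. Its vertices then lie deep in the current tree and are expensive to lift.

\paragraph{Our Approach.}
Following Bose et al., we fix a reference tree of logarithmic height, prove a lower bound at each of its nodes, and charge all restructuring to these bounds. They make this work by closing the reference tree, at a small cost in height, so that every part meets the rest of $G$ in a simple way. For bounded treewidth we apply their Steiner closure directly to a tree decomposition. For general graphs we need a different closure. We complete every separator to a clique, and set aside in every node a \emph{closed cut} that absorbs all small minimum cuts coming from outside the node. As a result, a request needs to interact with only $O(\log n)$ dense parts, and we can learn its cuts online at all scales simultaneously.

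\section{Computation model}\label{sec:model}

Throughout, $G=(V,E)$ is connected, $n=|V|\ge2$, and $h=\lfloor\log_2 n\rfloor+1$. For $C\subseteq V$, let $N(C)$ be the set of vertices outside $C$ with a neighbor in $C$.

\begin{defn}[Search tree on a graph]
A \emph{search tree} on $G$ consists of a root $r\in V$ whose subtrees are search trees on the components of $G-r$. Every vertex is its own ancestor, and its \emph{depth} is its number of ancestors.
\end{defn}

An ordering $\pi$ of $V$ defines a search tree $T(\pi)$, in which the root of each component is its first vertex. Every search tree arises from each ordering that lists parents before children.

\begin{obs}\label{obs:anc}
In $T(\pi)$, $u$ is an ancestor of $v$ if and only if $G$ has a $u$--$v$ path on which $u$ is first in $\pi$. So every connected set $A$ has a vertex $\tp(A)$ that is an ancestor of all of $A$.
\end{obs}

\begin{defn}[Rotation]
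Let $v$ have parent $p$. To \emph{rotate} $v$, take an ordering of the tree in which $v$ directly follows $p$, and exchange the two. Then $v$ takes the place of $p$, $p$ becomes a child of $v$, and the children of $v$ whose subtrees contain a neighbor of $p$ are handed to $p$.
\end{defn}

Exchanging two consecutive vertices is a rotation if they are connected in $G$ minus the earlier vertices. Otherwise it leaves the tree unchanged. This gives the following facts.

\begin{obs}\label{obs:rot}
\begin{enumerate}[(a)]
\item Rotating $v$ over $p$ changes $\tp(A)$ only if $p,v\in A$, and then only from $p$ to $v$. It changes every depth by at most one.
\item Consecutive rotations on disjoint pairs of vertices commute.
\item Moving $v$ to an earlier position takes one rotation for each ancestor of $v$ that it passes.
\end{enumerate}
\end{obs}

\begin{defn}[Model of computation]
A search for $x$ starts with a pointer at the root, and must bring the pointer to $x$ at some moment. Starting a search, moving the pointer along a tree edge, and rotating the vertex at the pointer each cost one unit. For a sequence $X=x_1,\dots,x_m$, let $\OPT=\OPT(G,X)$ be the least cost of serving $X$ from any initial tree. An online algorithm is \emph{$c$-competitive} if its (expected) cost is at most $c\cdot\OPT$ plus a term that depends only on $G$.
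\end{defn}

For trees this is the model of~\cite{BCIKL20}. We also use a \emph{relaxed cost}. Here rotations are allowed anywhere at unit cost, and a search pays in addition the depth of $x$ at one moment, the \emph{access}. The relaxed cost of an execution never exceeds its true cost. The converse holds up to a logarithmic factor.

\begin{lemma}\label{lem:lazy}
An online algorithm of relaxed cost $c$ can be simulated online at true cost $O(c\log n)$.
\end{lemma}

\begin{proof}
We keep a list of postponed rotations, which leads from the real tree to the simulated tree $T$. Suppose that $x$ is accessed at depth $d$, and let $U$ be its set of ancestors in $T$. Scan the list backwards. Whenever a rotation involves a vertex of $U$, select it and add both of its vertices to $U$. Let $q$ rotations be selected.

An unselected rotation is disjoint from all later selected ones, so the selected ones can be performed first. After them, $x$ has the same root path as in $T$, because the other rotations involve no vertex of that path. Going backwards along the selected rotations, $U$ stays closed under ancestors: each adds at most one vertex, a child of a vertex of $U$, and then takes place inside $U$. So they all take place in a connected subtree that contains the root and has at most $d+q$ vertices.

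We claim that $q'$ rotations in a connected subtree with $u$ vertices can be performed from its top at cost $O(u+q'\log q')$. Applying the claim in batches of $n$ gives cost $O(d+q\log n)$ for the search. Each rotation is selected at most once, so the lemma follows.

The claim is clear for $q'=1$. Otherwise, split the sequence into two halves and treat them in turn. Within a half, join two vertices if they are rotated with each other, and call the resulting components \emph{groups}. Rotations of different groups commute. A rotation changes only tree edges at its two vertices, and it preserves the partition of each group into connected subtrees. Since the two vertices of a rotation lie in one part, each group is a single connected subtree throughout. Traverse the $u$ vertices from the top, and process each group recursively on reaching it. A group with $q''$ rotations has at most $q''+1$ vertices, so each of the $O(\log q')$ further levels of recursion costs $O(q')$.
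\end{proof}

\section{Lower bound}\label{sec:lb}

We now bound $\OPT$ from below by a sum over the nodes of a fixed tree.

\begin{defn}[Reference tree]
The \emph{nodes} of the reference tree are connected vertex sets, and its root is $V$. For each node $C$, fix a smallest set $Q_C\subseteq C$ such that all components of $G[C\setminus Q_C]$ have at most $|C|/2$ vertices. These components are the children of $C$. Let $\lev(C)$ be the depth of $C$, and let $\lev(v)=\lev(C)$ for $v\in Q_C$.
\end{defn}

There are at most $h$ levels, and the \emph{separators} $Q_C$ partition $V$. The nodes of a level are the components left after deleting the separators of all earlier levels. In particular, $N(C)$ lies in the separators of proper ancestors of $C$. From now on $A,C,D$ denote nodes.

\begin{defn}[Labeling]
A \emph{labeling} of a graph is a map $a$ from its vertices to $\{-1,0,1\}$ such that no edge joins a $1$ to a $-1$. We write $|a|$ for its number of zeros.
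\end{defn}

\begin{lemma}\label{lem:linked}
If a labeling $a$ of $G[C]$ has at most $|C|/2$ positive vertices, then at most $|a|$ vertices of $Q_C$ have $a\ge0$. In particular, for every labeling $a$ of $G[C]$, one of the sets $\{v\in Q_C:a(v)\ge0\}$ and $\{v\in Q_C:a(v)\le0\}$ has size at most $|a|$.
\end{lemma}

\begin{proof}
Delete the zeros and the negative vertices of $Q_C$. Each remaining component is positive or lies in a child of $C$, so it has at most $|C|/2$ vertices. Hence we deleted at least $|Q_C|$ vertices, which is the first statement. It applies to $a$ or to $-a$.
\end{proof}

\begin{defn}[Rank and phases]
Call a subset of $C$ \emph{giant} if it has more than $|C|/2$ vertices. The \emph{rank} $r_C(W)$ of $W\subseteq C$ is the least size of a set $S$ such that no giant component of $G[C\setminus S]$ meets $W$. For an integer $s\ge1$, split $X$ greedily into maximal intervals, called \emph{phases}, whose requests in $C$ have rank at most $4s$. A boundary between two phases is a \emph{break}, and $p(C,s)$ is the number of breaks.
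\end{defn}

Rank is monotone, and adding one vertex raises it by at most one. So every phase but the last has rank exactly $4s$.

\begin{theorem}[Phase lower bound]\label{thm:phase}
For every $s\ge1$ we have $\sum_C s^2\,p(C,s)\le h\cdot\OPT$.
\end{theorem}

\begin{proof}
Fix an execution and a phase of $C$ of rank $4s$. We charge $s^2$ units of relaxed cost to this phase. We use only accesses to vertices of $C$ and rotations with both vertices in $C$. The nodes of a level are disjoint, so no unit is charged twice within a level, and the theorem follows.

If $s$ requests in $C$ are accessed at depth more than $s$, we charge those accesses. Otherwise the requests accessed at depth at most $s$, which we call \emph{shallow}, have rank at least $3s$.

\emph{Chains.} For $P\subseteq V$, let $F(P)$ be $C$ minus the giant component of $G[C\setminus P]$, or all of $C$ if there is none. Then
\begin{equation}\label{eq:step}
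F(P)\subseteq W\quad\Longrightarrow\quad r_C\bigl(W\cup F(P+v)\bigr)\le r_C(W)+1 .
\end{equation}
Indeed, let $S$ attain $r_C(W)$. A giant component left by $S+v$ avoids $W$, so it lies in $C\setminus F(P)$. It also avoids $v$, so it lies in $C\setminus F(P+v)$.

The \emph{chain} of $T(\pi)$ consists of the sets $F(P)$ for the prefixes $P$ of $\pi$. It depends only on the tree. Its members are $\emptyset=F_0\subset F_1\subset\cdots$, and $C\setminus F_{i+1}$ is the giant component, if any, left by deleting $\tp(C\setminus F_i)$ from $C\setminus F_i$. By~\eqref{eq:step}, $r_C(F_i)\le i$. A vertex outside $F_i$ has at least $i+1$ ancestors. So at its access, each shallow request lies in a member of rank at most $s$.

\emph{Counting rotations.} For $s\le b<2s$, let $W_b$ be the union of all chain members of rank at most $b$ seen so far in the phase. Initially $r_C(W_b)\le b$, and finally $r_C(W_b)\ge3s$. So $\sum_b r_C(W_b)$ grows by at least $s^2$.

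A rotation of $v$ over $p$ changes one prefix, from $P+p$ to $P+v$. The only possible new member is $F'=F(P+v)$, and it is new only if $p,v\in C$. The sets $F(P)$ and $F(P+p+v)$ are old members. Let $b'=r_C(F')$.
\begin{itemize}
\item For $b<b'$, the set $W_b$ is unaffected.
\item For $b>b'$, the set $F(P+p+v)$ contains $F'$ and has rank at most $b$ by~\eqref{eq:step}. So $W_b$ already contains $F'$.
\item For $b=b'$, we have $F(P)\subseteq W_b$, so the rank of $W_b$ grows by at most one by~\eqref{eq:step}.
\end{itemize}
Hence the phase contains at least $s^2$ rotations inside $C$.
\end{proof}

\section{Search Trees on Arbitrary Graphs}\label{sec:ub}

In this section we build an algorithm whose cost is within a polylogarithmic factor of the phase lower bound. For each \emph{scale} $j=0,1,2,\dots$, put
\[
s_j=(9h)^j,\qquad \mu_j=600h^7s_j,\qquad \beta_j=5h\mu_j .
\]
A pair $(C,j)$ is \emph{active} if $|Q_C|>\beta_j$. Only scales $j<h$ can be active. An active pair $(C,i)$ is a \emph{dependent} of an active pair $(D,j)$ if $C\supseteq D$ and $i<j$. There are at most $h$ dependents at each scale, so
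\begin{equation}\label{eq:dep}
\text{the sum of $s_i^2$ over $(D,j)$ and its dependents $(C,i)$ is at most } 2s_j^2 .
\end{equation}

\paragraph{High-level overview.}
Each active pair $(C,j)$ keeps a \emph{core}, a connected part of $C$ that contains most of $Q_C$ and has a small boundary. The boundaries are placed high in the search tree, so a vertex outside all cores of scale $j$ has depth $O(h\beta_j)$. We shrink the cores until the request lies in none of them. A new boundary vertex at scale $j$ is always chosen outside the cores of scale $j+1$ in $C$, which makes it cheap to lift. Vertex weights guide this choice, and a core is reset when its weights have grown too much.

\paragraph{Roadmap.}
Subsection~\ref{sub:closed} defines closed cuts. Subsection~\ref{sub:ref} builds from them the cuts that the algorithm has to learn. Subsection~\ref{sub:cores} turns cores into a search tree, and Subsection~\ref{sub:mark} chooses the weights to raise. Subsection~\ref{sub:alg} states the algorithm and bounds its cost.

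\subsection{Closed cuts}\label{sub:closed}

Let $H$ be $G$ with every separator $Q_C$ completed to a clique. This does not change the sets $N(C)$. Under any labeling of a subgraph induced in $H$, no separator contains both a $1$ and a $-1$.

Call a proper ancestor $A$ of $C$ \emph{$j$-separable} from $C$ if $H[C\cup(Q_A\cap N(C))]$ has a labeling with at most $s_j$ zeros that is $\ge0$ on $Q_A\cap N(C)$ and $\le0$ on $Q_C$. Let $Y_{C,j}$ be the union of the sets $Q_A\cap N(C)$ over these ancestors, and let $\Omega_{C,j}=C\cup Y_{C,j}$.

\begin{defn}[Closed cut]
Let $W\subseteq C$. A labeling of $H[\Omega_{C,j}]$ is \emph{admissible} for $W$ if it is $\ge0$ on $W\cup Y_{C,j}$ and $\le0$ on $Q_C$. The \emph{closed cut} $a_{C,j}[W]$ is the pointwise largest among the admissible labelings with the fewest zeros.
\end{defn}

This is well defined, because admissible labelings are closed under pointwise minimum and maximum, and
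\begin{equation}\label{eq:mod}
|\min(a,b)|+|\max(a,b)|=|a|+|b| .
\end{equation}
The same identity shows that $W\subseteq W'$ implies $a_{C,j}[W]\le a_{C,j}[W']$.

\begin{lemma}\label{lem:size}
Let $(C,j)$ be active. Then $|a_{C,j}[\emptyset]|\le hs_j$. If $r_C(W)\le4s_j$, then $|a_{C,j}[W]|\le s_{j+1}$.
\end{lemma}

\begin{proof}
Take the labelings that certify the $j$-separable ancestors, together with the constant $-1$ on $C$. Use their maximum on $C$, and their own values on $Y_{C,j}$. This is admissible for $\emptyset$ and has at most $hs_j$ zeros.

Now let $S$ attain $r_C(W)$. Since $|S|<|Q_C|$, it leaves a giant component. Label that component $-1$, label $S$ with $0$, and label the rest of $C$ with $1$. For each node $D\subseteq C$, Lemma~\ref{lem:linked} lets us remove one sign from $Q_D$ by changing at most $|S\cap D|$ labels to zero. For $D=C$ we can remove the positive sign. The result is a labeling of $H[C]$ with at most $(h+1)|S|\le8hs_j$ zeros that is $\ge0$ on $W$ and $\le0$ on $Q_C$. Including it in the maximum above gives at most $9hs_j=s_{j+1}$ zeros.
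\end{proof}

The next lemma is the reason for these definitions. It says that a closed cut of a node absorbs the closed cuts of its ancestors at the previous scale.

\begin{lemma}[Absorption]\label{lem:abs}
Let $D\subseteq C$, let $a=a_{C,j}[W]$ satisfy $|a|\le s_{j+1}$, and let $f=a_{D,j+1}[W']$.
\begin{enumerate}[(i)]
\item If $a\le0$ on $Q_D$ and $W\cap D\subseteq W'$, then $a\le f$ on $D$.
\item If $a\ge0$ on $Q_D$ and $D\ne C$, then $-a\le f$ on $D$.
\end{enumerate}
In particular, if $W\cap D\subseteq W'$, then $f\ge0$ at every zero of $a$ in $D$.
\end{lemma}

\begin{proof}
Let $b=a$ in case (i) and $b=-a$ in case (ii), so that $b\le0$ on $Q_D$. Let $\Omega=\Omega_{C,j}\cap\Omega_{D,j+1}$. It contains $D$, and $f\ge0$ on $\Omega\setminus D$.

We first show that every $v\in N(D)\cap\Omega_{C,j}$ with $b(v)=1$ lies in $\Omega$. Let $v\in Q_A$. The whole clique $Q_A\cap N(D)$ lies in $\Omega_{C,j}$, either because $A\subseteq C$ or by the definition of $Y_{C,j}$. So $b\ge0$ on this clique, and $b$ certifies that $A$ is $(j+1)$-separable from $D$.

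Define $b'$ from $b$, and $f'$ from $f$, by using $\min(b,f)$ and $\max(b,f)$, respectively, on $\Omega$. Both are labelings. For $b'$, a bad edge would join some $u\in\Omega$ with $f(u)=-1$ to some $v\notin\Omega$ with $b(v)=1$. Then $u\in D$ and $v\in N(D)$, which we have just excluded. For $f'$, note that $f'\ge f$ and that $f\ge0$ outside $\Omega$.

The labeling $f'$ is admissible for $W'$, because $f'\ge f$ and $b\le0$ on $Q_D$. In case (i), $b'$ is admissible for $W$, because $b'\le a$ and $f\ge0$ on $(W\cup Y_{C,j})\cap\Omega$. In case (ii), $-b'$ is admissible for $W$, because $-b'\ge a$ and $f\ge0$ on $Q_C\cap\Omega$. In both cases $|b'|\ge|b|$, so $|f'|\le|f|$ by~\eqref{eq:mod}. The maximality of $f$ gives $f'=f$, that is, $b\le f$ on $\Omega$.

For the last statement, one of the two cases applies because $Q_D$ is a clique.
\end{proof}

\begin{defn}[Static core]
For an active pair $(C,j)$, consider the subgraph of $H$ induced by the negative vertices of $a_{C,j}[\emptyset]$. The \emph{static core} $Z_{C,j}\subseteq C$ is its unique component that meets $Q_C$.
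\end{defn}

Lemmas~\ref{lem:size} and~\ref{lem:abs} give the following.

\begin{obs}\label{obs:static}
For active pairs, $Z_{C,j+1}\subseteq Z_{C,j}$. The set $Z_{C,j}$ has at most $hs_j$ neighbors in $H[C]$, and none of them lies in a set $Z_{D,j+1}$ with $D\subseteq C$.
\end{obs}

\subsection{Reference cuts}\label{sub:ref}

The objects of this subsection depend on future requests and are used only in the analysis. The breaks of an active pair $(C,j)$ are those of $C$ for $s=s_j$. A \emph{period} of $(C,j)$ is a maximal interval containing no break of $(C,j)$, nor of any pair that has $(C,j)$ as a dependent. Thus a period of $(C,j)$ lies within one of its phases, and within a period of every active pair $(D,j+1)$ with $D\subseteq C$.

\begin{lemma}\label{lem:ref}
There are sets $R_{C,j}\subseteq C$ of size at most $9h^2s_j$, each fixed during every period of $(C,j)$, with the following property. For the current request $x$, each active pair $(C,j)$ with $x\in C$ has a labeling $g_{C,j}$ of $H[C]$ such that:
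\begin{enumerate}[(a)]
\item $g_{C,j}(x)\ge0$, $g_{C,j}\le0$ on $Q_C$, and all zeros of $g_{C,j}$ lie in $R_{C,j}$;
\item if $(D,j+1)$ is active and $x\notin D\subseteq C$, then $g_{C,j}$ has no zero in $Z_{D,j+1}$;
\item if $(D,j+1)$ is active and $x\in D\subseteq C$, then $g_{D,j+1}\ge0$ at every zero of $g_{C,j}$ in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the set of requests in $C$ during the current period, and let $a=a_{C,j}[W]$. For $\lev(C)\le\ell\le h$, put
\[
W^\ell=\{v\in C: a(v)\ge0,\ \lev(v)\le\ell\},\qquad a^\ell=a_{C,j}[W^\ell].
\]
Since $a$ is admissible for $W^\ell$, we have $|a^\ell|\le|a|\le s_{j+1}$. Also $a^\ell\le a^{\ell+1}\le a^h=a$. Hence
\begin{equation}\label{eq:agree}
\text{for $v\in C$ with $\lev(v)\le\ell$,}\qquad a^\ell(v)=-1\iff a(v)=-1 .
\end{equation}
Let $R_{C,j}$ consist of the zeros in $C$ of all the $a^\ell$. Let $\lambda(v)$ be the level of the smallest node containing both $v$ and $x$, and define
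\[
g_{C,j}(v)=a^{\lambda(v)}(v).
\]

To see that this is a labeling, take an edge $uv$ with $\lambda(u)<\lambda(v)=\ell$. Then $u$ is a neighbor of the level-$\ell$ node containing $x$. So $u$ lies in the separator of a node containing $x$, and $\lev(u)=\lambda(u)$. By monotonicity and~\eqref{eq:agree}, $g_{C,j}(u)$ equals $0$ or $a^\ell(u)$. Since $g_{C,j}(v)=a^\ell(v)$, the edge is valid. Part (a) holds because $x\in W$ and $\lev(x)=\lambda(x)$.

For (b) and (c), let $v\in D$ be a zero of $g_{C,j}$, and let $\ell=\lambda(v)$. If $x\notin D$, then $\lev(D)>\ell$, so $W^\ell\cap D=\emptyset$. Lemma~\ref{lem:abs} gives $a_{D,j+1}[\emptyset](v)\ge0$, which proves (b).

If $x\in D$, then $\lev(D)\le\ell$. Let $W'$, $f$, $W'^\ell$, $f^\ell$ be the objects defined above for the pair $(D,j+1)$. The nesting of periods gives $W\cap D\subseteq W'$. We need $f^\ell(v)\ge0$. If $D\ne C$ and $a^\ell\ge0$ on $Q_D$, this follows from Lemma~\ref{lem:abs}(ii). Otherwise $a\le0$ on $Q_D$, either because $D=C$, or by~\eqref{eq:agree} and the fact that $Q_D$ is a clique. Lemma~\ref{lem:abs}(i) gives $a\le f$ on $D$, so $W^\ell\cap D\subseteq W'^\ell$. A second application of the lemma gives $f^\ell(v)\ge0$.
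\end{proof}

\subsection{Maintaining cores}\label{sub:cores}

Each active pair $(C,j)$ keeps a \emph{core} $K_{C,j}\subseteq Z_{C,j}$, which is connected in $H$ and meets $Q_C$. Its \emph{boundary} $S_{C,j}$ is its set of neighbors in $H[C]$. Note that $Q_C\subseteq K_{C,j}\cup S_{C,j}$. For inactive pairs we put $K_{C,j}=\emptyset$ and $S_{C,j}=Q_C$.

An active pair also keeps a \emph{weight} $w_{C,j}(v)\in[1/n,4]$ for each $v\in C$. The \emph{length} of $v$ is $\len(v)=w_{C,j}(v)-1/n$. The length of a path is the sum over all its vertices, and the \emph{mass} of the pair is the total length of $C$. We maintain three invariants for all active pairs.
\begin{enumerate}[({I}1)]
\item $K_{C,j+1}\subseteq K_{C,j}$.
\item $|S_{C,j}|\le\beta_j$. (This also holds for inactive pairs.)
\item No core $K_{D,j+1}$ with $D\subseteq C$ contains a vertex of $S_{C,j}$, or a vertex of positive length for $(C,j)$.
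\end{enumerate}

\paragraph{The search tree.}
The \emph{key} of $v$ is the lexicographically least pair $(\lev(C),j)$ with $v\in S_{C,j}$. Its first coordinate is at most $\lev(v)$. Our search tree on $G$ is $T(\pi)$, where $\pi$ sorts the vertices by key and breaks ties in a fixed way.

\begin{lemma}\label{lem:depth}
Suppose that $v\in C$ lies in no core $K_{D,j}$ with $D\subseteq C$. Then at most $2h\beta_j$ ancestors of $v$ have a key with first coordinate at least $\lev(C)$.
\end{lemma}

\begin{proof}
Let $u$ be such an ancestor, with key $(\ell,i)$. Take a $u$--$v$ path on which $u$ is first. It avoids the separators of all levels before $\ell$. So it lies in the level-$\ell$ node $D\subseteq C$ that contains $v$, and $u\in S_{D,i}$.

Suppose that $i>j$. Then the path avoids $S_{D,j}$. In particular $S_{D,i}\ne S_{D,j}$, so $(D,j)$ is active. By (I1), $S_{D,i}\subseteq K_{D,j}\cup S_{D,j}$, so $u\in K_{D,j}$. But a path in $D$ cannot leave $K_{D,j}$ without meeting $S_{D,j}$. Therefore $i\le j$, and each level contributes at most $\sum_{i\le j}\beta_i\le2\beta_j$ ancestors.
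\end{proof}

\begin{lemma}\label{lem:update}
Suppose that one core $K_{C,j}$ changes, and that the invariants hold before and after. Then the search tree can be updated with $O(h\beta_{j+1})$ rotations for each vertex that enters or leaves $S_{C,j}$.
\end{lemma}

\begin{proof}
Let $M$ be the set of vertices whose key changes, so that $|M|\le2\beta_j$. Their old and new keys have first coordinate at least $\lev(C)$. Move them, one at a time, to the start of the block of all such keys. By (I3), Lemma~\ref{lem:depth} applies to them at scale $j+1$, so each passes at most $2h\beta_{j+1}+|M|$ ancestors. The same ordering can be reached from the new ordering at the same cost, and we perform those moves in reverse.
\end{proof}

Cores change in only two ways.

\paragraph{Resetting.}
To \emph{reset} $(C,j)$, set $K_{C,j}=Z_{C,j}$ and all its weights to $1/n$. We always reset a pair together with its dependents, in increasing order of scale. By Observation~\ref{obs:static}, each of these steps preserves the invariants. An \emph{epoch} of a pair is the time between two of its resets.

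\paragraph{Carving.}
Write $K=K_{C,j}$. A vertex $u\in K$ is \emph{far} if every path in $H[K]$ from $u$ to $Q_C$ has length more than $1$. Suppose that $u$ is far and that the mass is at most $\mu_j$. For $v\in K$, let $d(v)$ be the least length of a $u$--$v$ path in $H[K]$, not counting $v$ itself. Put
\[
I_t=\{v:d(v)+\len(v)\le t\},\qquad B_t=\{v:d(v)\le t<d(v)+\len(v)\},\qquad \vol(t)=\int_0^t|B_\tau|\,d\tau .
\]
All neighbors of $I_t$ in $K$ lie in $B_t$. For $t\le1$, the set $I_t$ misses $Q_C$, so $B_t\ne\emptyset$. Thus $\vol(1/2)\ge1/2$, while $\vol(1)\le4n$. Since $\ln(8n)\le2h$, some $t\in[1/2,1]$ satisfies $|B_t|\le4h\vol(t)$. To \emph{carve} at $u$, delete $I_t\cup B_t$ from $K$ and keep the component that meets $Q_C$. This removes $u$ from the core.

\begin{lemma}\label{lem:carve}
Suppose that weights are raised only at vertices of the current core. Then carving is well defined and preserves the invariants, and at most $\beta_j$ vertices ever belong to $S_{C,j}$ during one epoch.
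\end{lemma}

\begin{proof}
Every new boundary vertex lies in $B_t$. The volume $\vol(t)$ is at most the length of the deleted vertices, which do not return during the epoch. So the sets $B_t$ of an epoch have total size at most $4h\mu_j$. Together with the initial boundary, this makes at most $\beta_j<|Q_C|$ vertices. Every vertex of $Q_C$ outside the core is among them. So some vertex of $Q_C$ survives, and (I2) holds.

Vertices of $B_t$ have positive length, so (I3) is preserved. If $K_{C,j+1}$ is nonempty, it is connected, meets $Q_C$, and has length zero by (I3). It therefore avoids both $B_t$ and $I_t$, and stays in the new core. This gives (I1).
\end{proof}

\subsection{Marking vertices}\label{sub:mark}

Suppose that the request $x$ lies in $K_{C,0}$ and that no core has a far vertex. We want a set of small total weight that meets one of the unknown sets $R_{D,j}$, while respecting (I3).

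A \emph{terminal of scale $j$} is a pair $(D,u)$ with $x\in D$ and $u\in K_{D,j}$. We start with the single terminal $(C,x)$ of scale $0$, and process the scales in increasing order. For given $j$ and $D$, call a core $K_{D',j+1}$ with $D'\subseteq D$ \emph{own} if $x\in D'$, and \emph{foreign} otherwise. For each $j$ and $D$, all own cores start as \emph{unused}.

For each terminal $(D,u)$ of scale $j$ in turn, take a path $\Gamma$ of length at most $1$ in $H[K_{D,j}]$ from $u$ to $Q_D$. Walk along $\Gamma$ from $u$ to its end, applying to the current vertex $v$ the first rule that fits.
\begin{enumerate}
\item If $v$ lies in a used own core $K_{D',j+1}$, create the terminal $(D',v)$ of scale $j+1$ and stop the walk.
\item If $v$ lies in an unused own core $K_{D',j+1}$, let $v'$ be the last vertex of $\Gamma$ in that core. Create the terminals $(D',v)$ and $(D',v')$ of scale $j+1$, declare the core used, and continue after $v'$.
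\item If $v$ lies in a foreign core, go on to the next vertex.
\item Otherwise \emph{mark} the triple $(D,j,v)$ and go on to the next vertex.
\end{enumerate}

\begin{lemma}\label{lem:mark}
The weights $w_{D,j}(v)$ of the marked triples sum to at most $4h^4$. Some marked triple has $v\in R_{D,j}$.
\end{lemma}

\begin{proof}
At most $h$ nodes contain $x$, and each has at most $h$ own cores at a given scale. So Rule~2 is applied at most $h^2$ times per scale, and the number of terminals grows by at most $2h^2$ from one scale to the next. There are therefore at most $2h^4$ walks in total. Each path has weight at most $2$, which proves the first statement.

Suppose that the second statement fails. We show, by downward induction on $j$, that every terminal $(D,u)$ of scale $j$ is joined to $Q_D$ by a path in $H[D]$ that has no zero of $g_{D,j}$. By Lemma~\ref{lem:ref}(a), $g_{D,j}$ is $-1$ all along such a path. For the terminal $(C,x)$ this contradicts $g_{C,0}(x)\ge0$.

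Fix $j$ and $D$, and call a path in $H[D]$ \emph{clear} if it has no zero of $g_{D,j}$. By induction, each terminal $(D',v)$ of scale $j+1$ with $D'\subseteq D$ is joined to $Q_{D'}$ by a path on which $g_{D',j+1}=-1$. This path is clear by Lemma~\ref{lem:ref}(c). As $Q_{D'}$ is a clique, any two terminals of scale $j+1$ with the same node $D'$ are joined by a clear path.

A vertex treated by Rule~3 is not a zero, by Lemma~\ref{lem:ref}(b). A vertex treated by Rule~4 is not a zero, by our assumption and Lemma~\ref{lem:ref}(a). So all vertices visited by one walk are joined by clear paths. The walk ends either in $Q_D$, or at a terminal of a core that was used by an earlier walk for $j$ and $D$. Induction on the order of the walks joins all visited vertices to $Q_D$ by clear paths.
\end{proof}

\subsection{Our Algorithm}\label{sub:alg}

Initially all active pairs are in their reset state. On a request $x$, we repeat the following \emph{round} as long as $x$ lies in some core $K_{C,0}$.
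\begin{enumerate}
\item Run the marking procedure. Multiply the weight $w_{D,j}(v)$ of every marked triple by $1+1/s_j$.
\item While some pair $(D,j)$ has mass more than $\mu_j$, reset it together with its dependents. Call this an \emph{overflow} of $(D,j)$.
\item While some core has a far vertex, carve at that vertex.
\end{enumerate}
We then access $x$. Every change of a core is applied to the search tree by Lemma~\ref{lem:update}.

A marked vertex lies in $K_{D,j}$ and in no core $K_{D',j+1}$ with $D'\subseteq D$. So Step~1 preserves (I3) and meets the hypothesis of Lemma~\ref{lem:carve}. A marked weight is at most $2$ before it is raised, so all weights stay at most $4$.

\paragraph{Bounding the cost.}
Let $\mathcal F$ be the sum of $s_j^2$ over all overflows, where $j$ is the scale of the overflow. Let $\mathcal B$ be the same sum over all breaks of active pairs. Let $\Psi$ be the same sum over all active pairs, so that $\Psi=O(n^2)$.

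\begin{lemma}\label{lem:pot}
The number of rounds is finite, and $\mathcal F\le\mathcal B+18h^3\Psi$.
\end{lemma}

\begin{proof}
Consider any finite part of the execution from its start, with $\rho$ rounds. Define
\[
\Phi=\sum_{(C,j)\text{ active}}\ s_j\sum_{v\in R_{C,j}}\ln\frac4{w_{C,j}(v)} .
\]
The term of $(C,j)$ lies between $0$ and $s_j\cdot9h^2s_j\cdot\ln(4n)\le18h^3s_j^2$. By Lemma~\ref{lem:mark}, Step~1 lowers $\Phi$ by at least $\min_j s_j\ln(1+1/s_j)\ge1/2$.

The potential rises only at an overflow or a break. Either event affects one pair $(D,j)$ and its dependents, so by~\eqref{eq:dep} it adds at most $36h^3s_j^2$. Hence
\[
\rho/2\le18h^3\Psi+36h^3(\mathcal F+\mathcal B).
\]
On the other hand, raising a weight $w$ at scale $j$ adds $w/s_j$ to the mass, and an overflow discards a mass of more than $\mu_j=600h^7s_j$. By Lemma~\ref{lem:mark},
\[
600h^7\mathcal F\le4h^4\rho\le144h^7\Psi+288h^7(\mathcal F+\mathcal B).
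\]
This gives the bound on $\mathcal F$. The first inequality then bounds $\rho$.
\end{proof}

\begin{theorem}\label{thm:main}
Every connected graph on $n$ vertices has a deterministic online search tree algorithm of cost $O(\log^{21}n)\cdot\OPT+n^2\log^{O(1)}n$.
\end{theorem}

\begin{proof}
Any initial tree can be turned into ours at cost $O(n^2)$. By Lemma~\ref{lem:depth}, each access is at depth at most $2h\beta_0=O(h^9)$.

During an epoch of $(C,j)$, a vertex that leaves $S_{C,j}$ does not return. So by Lemmas~\ref{lem:update} and~\ref{lem:carve}, the epoch and its final reset cost $O(\beta_j\cdot h\beta_{j+1})=O(h^{18}s_j^2)$ rotations. By~\eqref{eq:dep}, all epochs together, including the unfinished ones, cost $O(h^{18}(\mathcal F+\Psi))$.

Theorem~\ref{thm:phase}, summed over at most $h$ scales, gives $\mathcal B\le h^2\OPT$. By Lemma~\ref{lem:pot} and $m\le\OPT$, the relaxed cost is $O(h^{20}\OPT+h^{21}n^2)$. Lemma~\ref{lem:lazy} completes the proof.
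\end{proof}

\section{Tango Trees on Graphs of Bounded Treewidth}\label{sec:tw}

Let $G$ have treewidth $k$. Here we can use preferred paths, as in~\cite{DHIP07,BCIKL20}. For a search tree $P$ and a vertex $z$, let $P(z)$ be the vertex set of the subtree of $z$, and let $B(z)=\{z\}\cup N(P(z))$. All vertices of $B(z)$ are ancestors of $z$. Put $b=3(k+1)$.

\subsection{Building the reference tree}

Every tree with at most $n$ vertices has a Steiner-closed search tree of height at most $2\log_2n+2$~\cite[Corollary~4.4]{BCIKL20}. In it, every subtree has at most two neighbors in the underlying tree~\cite{BK22}. This yields the following form of the balancing theorem of Bodlaender and Hagerup~\cite{BH98}.

\begin{lemma}\label{lem:twref}
There is a search tree $P$ on $G$ of height $O(k\log n)$ such that $|B(z)|\le b$ for all $z$.
\end{lemma}

\begin{proof}
Take a tree decomposition of width $k$ with at most $n$ bags, and a Steiner-closed search tree $\mathcal T$ on its tree of bags. Let $t(v)$ be the top, in $\mathcal T$, of the bags that contain $v$. Order $V$ by the depth of $t(v)$, and let $P$ be the resulting search tree.

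Fix $z$, and let $\mathcal T_z$ be the subtree of $t(z)$. It has at most two neighboring bags. They are proper ancestors of $t(z)$, so all their vertices precede $z$. Hence the vertices of $P(z)$ occur only in bags of $\mathcal T_z$. A neighbor of $P(z)$ occurs in $\mathcal T_z$ and precedes $z$, so it lies in $t(z)$ or in a neighboring bag. This gives $|B(z)|\le b$. It also shows that if $u$ is an ancestor of $z$, then $t(u)$ is an ancestor of $t(z)$, which bounds the height.
\end{proof}

The \emph{preferred child} of $z$ in $P$ is the child whose subtree contains the latest request strictly below $z$. It is arbitrary before the first such request. The edges to preferred children form the \emph{preferred paths}. The interleave bound carries over to graphs.

\begin{lemma}\label{lem:inter}
Preferred children change at most $2\OPT+n$ times in total.
\end{lemma}

\begin{proof}
Modify an optimal execution so that at each access it rotates the request to the root and back. It then makes at most $2\OPT$ rotations. Between two requests in different child subtrees of $z$, the vertex $\tp(P(z))$ must leave the first subtree. By Observation~\ref{obs:rot}(a), this takes a rotation of two vertices whose lowest common ancestor in $P$ is $z$. So every change at $z$, except possibly the first, has a rotation of its own.
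\end{proof}

\subsection{Maintaining preferred paths}

For $v$ on a preferred path $\Pi$, let $I(v)=\{\dep_P(z):z\in\Pi,\ v\in B(z)\}$. This is an interval of integers starting at $\dep_P(v)$. The \emph{priority} of $v$ is the largest $i$ such that $I(v)$ contains a multiple of $2^i$. There are $\eta=O(\log(k\log n))$ possible priorities.

Order the vertices first by the number of non-preferred edges above them in $P$, then by decreasing priority, and then in a fixed way. Let $T$ be the resulting search tree. Let $\Pi_0$ be the preferred path that starts at the root of $P$.

\begin{lemma}\label{lem:twops}
Every $v\in\Pi_0$ has depth at most $b\eta$ in $T$. When the preferred child of some $z\in\Pi_0$ changes, $T$ can be updated at true cost $O(b^2\eta)$.
\end{lemma}

\begin{proof}
Let $u$ be an ancestor of $v$ in $T$, of priority $i$. Then $u\in\Pi_0$. Take a $u$--$v$ path on which $u$ is first, and list its vertices that lie on $\Pi_0$. Two consecutive ones are adjacent, or are both neighbors of one subtree hanging off $\Pi_0$. In either case they lie in a common set $B(z)$ with $z\in\Pi_0$, so their intervals meet.

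The union of these intervals is therefore an interval that contains $\dep_P(v)$ and no multiple of $2^{i+1}$. So the multiple of $2^i$ in $I(u)$ is determined by $v$ and $i$. It belongs to at most $b$ intervals of $\Pi_0$. This proves the depth bound.

Now let the preferred child of $z$ change. Move the vertices of $B(z)\subseteq\Pi_0$ to the front of the order. Each move costs $O(b\eta)$, including pointer moves. No interval outside $B(z)$ is affected by the change. Each component of $G-B(z)$ is a child subtree of $z$ or is disjoint from $P(z)$, so within it the numbers of non-preferred edges all shift by the same amount. Hence, with $B(z)$ in front, the old and new orders give the same tree. We finish by moving $B(z)$ to its new positions, again at cost $O(b^2\eta)$.
\end{proof}

\begin{theorem}\label{thm:tw}
Every connected graph of treewidth $k$ has a deterministic online search tree algorithm that is $O(k^2\log(k\log n))$-competitive.
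\end{theorem}

\begin{proof}
On a request $x$, change the preferred children on the way to $x$ from top to bottom, and then access $x$. Each change takes place on the current $\Pi_0$, and in the end $x\in\Pi_0$. By Lemmas~\ref{lem:inter} and~\ref{lem:twops}, the total cost is $O(b^2\eta(\OPT+n))$, plus $O(n^2)$ to build the first tree.
\end{proof}

\section{Dynamic Optimality Fails on Graphs}\label{sec:online}

We finally show that no constant ratio is possible for all graphs. The adversary is oblivious.

\begin{theorem}\label{thm:online}
For infinitely many $n$, there is a chordal graph on $n$ vertices on which every randomized online algorithm has competitive ratio $\Omega(\log\log n)$.
\end{theorem}

\begin{proof}
Let $\kappa$ be large, $M=4^\kappa$, and $L=2^\kappa M$. A \emph{gadget} is obtained from the complete $\kappa$-ary tree of height $\kappa$, with leaves at height $0$. Each tree node of height $i$ becomes a clique on $2^i$ vertices, completely joined to the clique of its parent. The graph has a clique $U$ on $2M$ vertices and $L$ gadgets, whose root cliques are completely joined to $U$. It is chordal and has $n=2^{O(\kappa\log\kappa)}$ vertices. So it suffices to prove the bound $\Omega(\log\kappa)$.

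\paragraph{The requests.}
A \emph{session} in a gadget is generated as follows. The root is chosen. Each chosen inner node independently chooses its first $\nu$ children, where $\Pr[\nu\ge t]=2^{1-t}$ for $1\le t\le\kappa$. The chosen leaves are requested from left to right. The expected number of requests is $(2-2^{1-\kappa})^\kappa$, which lies between $2^{\kappa-1}$ and $2^\kappa$.

The input consists of many independent \emph{stages}. With probability $1/2$, a stage requests a uniformly random vertex of $U$. Otherwise it runs a session in a uniformly random gadget. We show that the expected cost of a stage is $O(L/\log\kappa)$ offline, and at least $L/8$ for every deterministic online algorithm. Averaging over the random choices of an algorithm then proves the theorem.

\paragraph{Offline cost.}
A \emph{cover} is a set of cliques that includes an ancestor of every requested leaf. Let $2^i\gamma_i$ be the expected minimum number of vertices in a cover, for the subtree of a chosen node of height $i$. We can take the node's own clique or cover its children. By Jensen's inequality and $\E\nu\le2$,
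\[
\gamma_i\le\E\min(1,\nu\gamma_{i-1}/2)\le\gamma_{i-1}-\Pr[\nu\gamma_{i-1}\ge4],\qquad\gamma_0=1 .
\]
Let $t=\lfloor\log_2\kappa\rfloor$. As long as $\gamma_{i-1}\ge4/t$, the decrease is at least $2^{1-t}\ge2/\kappa$. Hence $\gamma_\kappa<4/t$.

The offline algorithm orders $U$ first and then each gadget from the top down, so all depths are at most $3M$. For a session, it moves a minimum cover to the front and afterwards moves it back, at cost $O(M)$ per vertex. In between, each request has depth $O(2^\kappa)$. The expected cost of a stage is $O(M+M2^\kappa\gamma_\kappa)=O(L/\log\kappa)$.

\paragraph{Online cost.}
We bound the relaxed cost. The clique $U$ always lies on one root path. Let $u_i$ be its $i$-th vertex from the top at the current moment. Call a gadget \emph{clean} if it lies in the subtree of $u_M$. Any other gadget has a vertex outside this subtree and adjacent to it, and that vertex is an ancestor of $u_M$.

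Suppose that at least $L/2$ gadgets are not clean when a stage begins. With probability at least $1/4$, the stage requests some $u_i$ with $i\ge M$. This vertex has depth at least $L/2$, so the search costs at least $L/2$ by Observation~\ref{obs:rot}(a). The expected cost is at least $L/8$.

Otherwise, with probability at least $1/4$, the stage is a session in a clean gadget. Fix $i\le M$. Say that a gadget vertex is \emph{bought at $i$} when it is rotated over $u_i$ during the session. Say that a request is \emph{paid at $i$} if it has at least $i$ ancestors in $U$ at its access. The relaxed cost is at least the total number of purchases and payments over all $i$. So it suffices to show that for each $i$ their expected number is at least $2^{\kappa-1}$. This gives a stage the expected cost $\frac14M2^{\kappa-1}=L/8$.

Let $x$ be a request that is not paid at $i$. We claim that, by its access, some clique on the way from $x$ to the gadget's root has been entirely bought at $i$. If not, take an unbought vertex from each of these cliques. They form a path $\Gamma$ from $x$, and $\Gamma+u$ is connected for every $u\in U$. The vertex $\tp(\Gamma)$ had at least $i$ ancestors in $U$ when the session began, and now has fewer. Apply Observation~\ref{obs:rot}(a) to the sets $\Gamma+u$. The number can drop from $i$ to $i-1$ only when a vertex of $\Gamma$ is rotated over $u_i$. This is a contradiction.

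Now condition on the history up to any request, and consider a clique of height $q$. The expected number of requests below it, from this request on, is at most $2^q$. This is immediate if the current leaf is not below the clique. If it is, then each ancestor of the leaf has at most one further chosen child in expectation, which gives at most $1+\sum_{r=1}^q2^{r-1}=2^q$ requests.

Completing the purchase of this clique takes $2^q$ purchases at $i$. So the expected number of requests not paid at $i$ is at most the expected number of purchases at $i$. Purchases and payments at $i$ together are therefore at least the number of requests in expectation, which is at least $2^{\kappa-1}$.
\end{proof}

\end{document}
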